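\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Et}{\widetilde{\mathbb E}}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Cy}{\mathcal C}
\newcommand{\Res}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\ep}{\epsilon}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\norm}[1]{\|#1\|}

\title[On mesh refinement and asymptotic freedom]{On mesh refinement and asymptotic freedom in the two-dimensional $H^{2|2}$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The supersymmetric hyperbolic sigma model $H^{2|2}$ on the square lattice is treated as a hierarchical probability model $(U,V)$ in which $U$ is Gaussian given $V$, and its behavior under refinement of the mesh is determined. Halving the mesh is shown to change the correlation across a cylinder in the same way as lowering the inverse temperature $W$ by $(\log 2)/(2\pi)+o(1)$, uniformly over all large systems. It follows that the localization length satisfies $\log\xi(W)\sim 2\pi W$, as predicted by asymptotic freedom. The same exponent is obtained for the vertex-reinforced jump process and the edge-reinforced random walk.
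\end{abstract}

\maketitle

\section{Introduction}

Nonlinear sigma models in two dimensions are expected to generate a length scale which is exponentially large in the inverse temperature. The mechanism, known as asymptotic freedom, was found by Polyakov \cite{Pol}. In the theory of disordered conductors this scale is the localization length. The $H^{2|2}$ model of Zirnbauer \cite{Zi} is the simplest sigma model of that theory, and by the work of Sabot and Tarr\`es \cite{ST} it also describes linearly reinforced random walks. This paper proves the predicted asymptotics of its localization length on the logarithmic scale.

Let us describe the problem. Once the fermionic variables are integrated out, the model consists of two real fields. The field $V$ has an explicit density, and given $V$ the field $U$ is Gaussian with density proportional to
\begin{equation}\label{intro}
 \exp\Big(-\frac W2\sum_{\{x,y\}}e^{V_x+V_y}(U_x-U_y)^2\Big).
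\end{equation}
Perturbation theory (see \cite{DFZ,DSZ}) suggests that a system with $N$ sites per side behaves like a system of bounded size with the smaller parameter
\begin{equation}\label{running}
 W-\frac1{2\pi}\log N .
\end{equation}
The localization length should therefore be about $e^{2\pi W}$. However, the expansion behind \eqref{running} is made for fixed $N$ and $W\to\infty$. Does the formula remain true when the two terms are comparable? And does it control the decay of correlations at distances where it has become negative?

We recall what is known. Exponential decay for small $W$ was proved by Disertori and Spencer \cite{DS}; see also \cite{ACK,ST}. In three dimensions there is no decay for large $W$ \cite{DSZ}. In the plane, Sabot \cite{Sa} and Kozma and Peled \cite{KP} obtained power-law upper bounds for every $W$, following the work of Merkl and Rolles \cite{MR} on edge reinforcement. The true rate for large $W$, and its relation to asymptotic freedom, is raised as a question in \cite{KP}. For the compact $O(n)$ models with $n\ge3$, exponential decay at all temperatures was recently obtained in \cite{O1} (see \cite{DHY} for $n=3$), and exact mass asymptotics for $n=4$ in \cite{O2}. Those results do not cover the present model. To our knowledge, the growth rate of its localization length has not been proved before.

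A similar hierarchical structure appears in Bayesian inverse problems. Helin \cite{He} studied a hierarchical prior $(U,V)$ on the circle in which, as in \eqref{intro}, the variable $V$ enters as the coefficient in the Dirichlet form of a conditionally Gaussian $U$. He proved that this non-Gaussian model is stable under dyadic refinement by reducing the question to the conditional covariance of $U$, which can be bounded by comparison and converges when $V$ does. Here the response of the model to a change of the mesh is a quadratic expression in conditional covariances, and these converge locally as $W\to\infty$. In two dimensions stability requires a shift of $W$ at each refinement, and this shift is what we compute. The results are the following:
\begin{itemize}
\item[(i)] Halving the mesh is equivalent to lowering $W$ by $(\log2)/(2\pi)+o(1)$. The error is uniform in the size of the system, even far beyond the localization length.
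\item[(ii)] The localization length is $e^{(2\pi+o(1))W}$.
\item[(iii)] Formula \eqref{running} holds to leading order up to that scale.
\end{itemize}

Several ideas are borrowed. The comparison of sizes $N$ and $2N$ is the step scaling of \cite{LWW}. We prove it by comparing two partial derivatives, in the manner of Aizenman and Grimmett \cite{AG}, and we pass to the limit with a discrete version of the defect measures of Tartar and G\'erard \cite{Ta,Ge}. Our formula for the derivative is a quantitative form of the monotonicity theorem of Poudevigne \cite{Pou}, and rests on the change of variables of \cite{STZ}.

The results are stated in Section 2. Section 3 treats the model on a general finite graph. In Section 4 we construct a family of models which joins the fine mesh to the coarse one and study the derivative along it. The theorems are proved in Section 5, and Section 6 applies them to reinforced walks.

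\section{General setting}

We write $f\preceq g$ if $f\le Cg$ for a constant $C$. Graphs are finite and connected and may have parallel edges. Let $X$ be the vertex set, let $W_e>0$ be edge weights, and let $W_{xy}$ be the total weight between $x$ and $y$. For $v\in\R^X$ and an oriented edge $e=(x,y)$ put
\[
 \psi_x=e^{v_x},\qquad \eta_e=v_x-v_y,\qquad c_e=W_e\psi_x\psi_y .
\]
Let $L=L(v)$ be the Laplacian with conductances $c_e$, so that $\langle u,Lu\rangle=\sum_ec_e(u_x-u_y)^2$. Let $D(v)$ be the determinant of $L$ with the row and column of one vertex removed. Set
\[
 d\nu_W(v)=(2\pi)^{-\frac{|X|-1}2}e^{-\sum_eW_e(\cosh\eta_e-1)}\sqrt{D(v)}\prod_{x\in X}\psi_x^{-1}\,dv,
\]
where $dv$ is Lebesgue measure in all coordinates but one. We only integrate functions which are homogeneous of degree one in $\psi$, so the additive constant in $v$ may be fixed in any convenient way. We use the following fact \cite{DSZ}, \cite[Thm.~2]{ST}: for every $a\in X$,
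\begin{equation}\label{norm}
 d\Pro_a=\psi_a\,d\nu_W\quad\text{is a probability measure.}
\end{equation}

\begin{definition}
The hierarchical model rooted at $a$ is the pair $(U,V)$ with $U_a=V_a=0$, where $V$ has distribution $\Pro_a$ and, given $V$, the field $U$ is centered Gaussian with precision $L(V)$. The correlation of two vertices is
\[
 m(a,b)=\E_ae^{V_b/2}=\int\sqrt{\psi_a\psi_b}\,d\nu_W .
\]
If an argument of $m$ is a set, its vertices are first identified.
\end{definition}

By \eqref{norm} we have $\E_a\psi_b=1$, and hence $m(a,b)=m(b,a)\le1$.

\begin{definition}
Give the edges of $B_n=[-n,n]^2\cap\Z^2$ the weight $W$, and let $\partial B_n=\{|x|_\infty=n\}$. The localization length $\xi(W)$ is defined by
\[
 \theta_n(W)=m(0,\partial B_n),\qquad \frac1{\xi(W)}=-\lim_{n\to\infty}\frac1n\log\theta_n(W).
\]
\end{definition}

The limit exists by Lemma \ref{boxes}. It is also the decay rate of the two-point function, because Lemma \ref{mono} gives
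\[
 \frac{\theta_n}{8n}\le\max_{x\in\partial B_n}\E_0e^{V_x/2}\le\theta_n
\]
in every finite connected subgraph of $\Z^2$ which contains $B_n$.

\begin{definition}
The cylinder $\Cy_N$ is the grid $\{1,\dots,N\}\times(\Z/4N\Z)$ with edges of weight $W$, together with two vertices $a$ and $b$. Edges of weight $2W$ join $a$ to each vertex of the first column and $b$ to each vertex of the last column. We put $m_N(W)=m(a,b)$.
\end{definition}

These graphs discretize one fixed cylinder with mesh $1/N$. The weight $2W$ reflects that the outer columns lie half a mesh from its ends. From now on
\[
 \gamma=\frac{\log2}{2\pi}.
\]
The main results follow. They are proved in Section 5.

\begin{theorem}\label{step}
For every $\ep>0$ there is $M$ such that for all $W\ge M$ and $N\ge M$
\[
 m_N(W-\gamma-\ep)\le m_{2N}(W)\le m_N(W-\gamma+\ep).
\]
\end{theorem}

\begin{theorem}\label{length}
The localization length satisfies
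\[
 \lim_{W\to\infty}\frac{\log\xi(W)}W=2\pi .
\]
\end{theorem}

Define the effective coupling by $g_N(W)=[32(1-m_N(W))]^{-1}$. The factor $32$ is chosen so that $g_N(W)\sim W$ for fixed $N$.

\begin{corollary}\label{flow}
Let $W\to\infty$, and let $N=N(W)$ be a power of two with $(\log N)/(2\pi W)\to s\in[0,\infty)$. Then $g_N(W)/W\to\max(1-s,0)$. If $s>1$, then $m_N(W)\to0$.
\end{corollary}

\section{The hierarchical model on a finite graph}

Fix distinct vertices $a$ and $b$. For functions of the differences of $V$ we write
\[
 \Et f=\E_a[e^{V_b/2}f].
\]
A measure of this type was used in \cite{MR}. The conditional covariance $\varphi_x=\operatorname{Cov}(U_x,U_a-U_b\mid V)$ solves $L\varphi=\one_a-\one_b$. Thus
\[
 i_e=c_e(\varphi_x-\varphi_y),\qquad e=(x,y),
\]
is the unit electrical current from $a$ to $b$. Similarly, $\Res(x,y)=\operatorname{Var}(U_x-U_y\mid V)$ is the effective resistance. We use standard facts on electrical networks from \cite[Ch.~2 and 9]{LP}.

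The first lemma is known \cite{STZ,SZ,LW}. We include the computation since we need it for the measure $\nu_W$. Put $\beta_x=\sum_yW_{xy}\psi_y/\psi_x$ and $H=\operatorname{diag}(\beta)-W$, so that $H\psi=0$ and $L=\operatorname{diag}(\psi)H\operatorname{diag}(\psi)$.

\begin{lemma}\label{reduce}
Let $\emptyset\ne Y\subset X$ and $O=X\setminus Y$. For fixed $v_Y$ the map $v_O\mapsto\beta_O$ is a diffeomorphism onto the set where $H_{OO}$ is positive definite. Its inverse is given by $\psi_O=H_{OO}^{-1}W_{OY}\psi_Y$. Moreover,
\[
 d\nu_W(v)=\rho(\beta_O)\,d\beta_O\,d\nu_K(v_Y).
\]
Here the weights $K$ are the off-diagonal entries of $W_{YY}+W_{YO}H_{OO}^{-1}W_{OY}$, and the probability density $\rho$ depends only on $W_{OO}$ and $w=W_{OY}\one$.
\end{lemma}

\begin{proof}
The matrix $L_{OO}$ is positive definite, and hence so is $H_{OO}$. Conversely, a positive definite $H_{OO}$ has an inverse with positive entries on each component of $O$, so the stated inverse map gives $\psi_O>0$. Since $\partial\beta_x/\partial v_y=-H_{xy}\psi_y/\psi_x$, we have $d\beta_O=\det H_{OO}\,dv_O$.

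The Schur complement of $L$ on $Y$ is the Laplacian with conductances $K_{xy}\psi_x\psi_y$. Therefore $D_W=D_K\det H_{OO}\prod_{O}\psi_x^2$. Finally, the identity $2\sum_eW_e\cosh\eta_e=\sum_X\beta_x$ gives
\[
 \sum_eW_e(\cosh\eta_e-1)=\sum_{\{x,y\}\subset Y}K_{xy}(\cosh(v_x-v_y)-1)+A,
\]
where $A=\frac12\langle\one,H_{OO}\one\rangle+\frac12\langle w,H_{OO}^{-1}w\rangle-\langle w,\one\rangle$. The claim follows with $\rho=e^{-A}\det(2\pi H_{OO})^{-1/2}$, which has mass one by \eqref{norm}.
\end{proof}

Take now $Y=\{x,y\}$ and normalize $\psi_x=e^{r/2}$, $\psi_y=e^{-r/2}$. We call the line obtained by fixing $\beta_O$ and varying $r$ a \emph{fibre} of the pair $e=(x,y)$. The weight $K=K_e$ is constant on a fibre. It equals $W_{xy}$ plus a nonnegative function of $\beta_O$, and $K\psi_x\psi_y=1/\Res(x,y)$. The measure $\nu_K$ has the density
\[
 q_K(r)=\sqrt{K/2\pi}\;e^{-K(\cosh r-1)}.
\]
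Every $\psi_z$ is a nonnegative combination of $e^{r/2}$ and $e^{-r/2}$. Consequently $\partial_rv_z=h_z-\frac12$, where $h$ is $L$-harmonic outside $Y$, $h_x=1$, $h_y=0$ and $0\le h\le1$. If $e$ is an edge, the identity $\langle h,L\varphi\rangle=\langle Lh,\varphi\rangle$ reads
\begin{equation}\label{recip}
 \delta:=h_a-h_b=i_eK_e/W_e .
\end{equation}

Put $Z_e=2\sqrt{K}\sinh(r/2)$. Then $q_K(r)\cosh(r/2)\,dr$ is the standard normal distribution in the variable $Z_e$. The even part of $\psi_a$ is a multiple of $\cosh(r/2)$, so $Z_e^2$ is the square of a standard normal variable $Z$ under $\Pro_a$. For $W_e\ge1$ we have
\begin{equation}\label{etaZ}
 |\eta_e|\le|Z_e|/\sqrt{W_e},\qquad e^{|\eta_e|}\le2+Z_e^2 .
\end{equation}
The choice $Y=\{a,b\}$ gives
\begin{equation}\label{kappa}
 m(a,b)=\E_a\kappa(K_{ab}),\qquad\kappa(K)=\int q_K\,dr=\E\Big(1+\frac{Z^2}{4K}\Big)^{-1/2}.
\end{equation}

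\begin{proposition}\label{russo}
The correlation $m=m(a,b)$ is nondecreasing and concave in each $W_e$, and convex in $W_e^{-2}$. If $W_e\ge1$, then with absolute constants
\begin{align}
 W_e^2\frac{\partial m}{\partial W_e}&\ge\frac1{20}\Et\,i_e^2,\label{russo1}\\
 W_e^2\frac{\partial m}{\partial W_e}&=\frac18\Et\Big[i_e^2\Big(1-\frac1{K_e}\Big)\Big]+O(W_e^{-3/2})\,\Et\,i_e^2 .\label{russo2}
\end{align}
\end{proposition}

\begin{proof}
On a fibre of $e$ let $F(r)=\sqrt{\psi_a\psi_b}$ and $\mu(K)=\int q_KF\,dr$. Then $m=\int\mu(K_e)\rho\,d\beta_O$, and neither $\rho$ nor $F$ depends on $W_e$. From $\psi_z''=\psi_z/4$ we get
\[
 |F'/F|\le\tfrac12,\qquad F''=\tfrac14(1-\delta^2)F,
\]
and $\delta F^2=\psi_a'\psi_b-\psi_a\psi_b'$ is independent of $r$. Direct differentiation shows that $K^2(\partial_K^2-2\partial_K)q_K=\partial_r^2q_K-q_K/4$. Integrating by parts in $r$, we obtain
\[
 2\mu'-\mu''=\tfrac14j,\qquad j(K)=K^{-2}\int\delta^2Fq_K\,dr .
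\]
Since $\mu(K)\to F(0)$ as $K\to\infty$, the solution of this equation is
\begin{equation}\label{muprime}
 \mu'(K)=\frac14\int_0^\infty e^{-2s}j(K+s)\,ds .
\end{equation}

We may assume that $j$ is not identically zero. It is then a positive multiple of $K^{-3/2}\int e^{-K(\cosh r-1)}F^{-3}dr$. Let $\langle\cdot\rangle$ be the average with respect to this integrand and put $\tau=\tanh(r/2)$. Then
\[
 -Kj'/j=\tfrac32+\langle K(\cosh r-1)\rangle .
\]
Since $\cosh r-1=\tau\sinh r$, another integration by parts gives
\[
 \langle K(\cosh r-1)\rangle=\big\langle\tfrac12(1-\tau^2)-3\tau F'/F\big\rangle\le\tfrac32 .
\]
As $2\tau^2\le\cosh r-1$, it follows that $\langle\tau^2\rangle\le1/K$. Hence
\[
 \tfrac32\le-Kj'/j\le3\quad\text{for }K>0,\qquad -Kj'/j=2+O(K^{-1/2})\quad\text{for }K\ge1 .
\]
Thus $j$ decreases and $K^3j$ increases. By \eqref{muprime}, $\mu'(K_e)$ is nonnegative and nonincreasing in $W_e$, while $W_e^3\mu'(K_e)$ is nondecreasing. This proves the first assertions. Differentiation under the integral is allowed because $\mu'\le\mu/(8K^2)$.

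For $K\ge1$ the ratio $j(K+s)/j(K)$ is at least $e^{-3s}$ and equals $1-2s/K+O((s+s^2)K^{-3/2})$. So $\mu'\ge j/20$ and $\mu'=\frac18j\,(1-1/K+O(K^{-3/2}))$. By \eqref{recip} we have $W_e^2j(K_e)=\int i_e^2Fq_K\,dr$, which completes the proof.
\end{proof}

\begin{lemma}\label{mono}
\begin{itemize}
\item[(i)] The correlation does not decrease when edges or vertices are added, or when vertices are identified. As $W_e\to\infty$, it tends to its value in the graph with $e$ contracted.
\item[(ii)] If a vertex $o$ separates $a$ from $b$, then $m(a,b)=m(a,o)m(o,b)$. Each factor may be computed in its own part of the graph.
\item[(iii)] If $a\notin A=\bigcup_jA_j$, then $m(a,A)\le\sum_jm(a,A_j)$.
\end{itemize}
\end{lemma}

\begin{proof}
With the normalization $\psi_o=1$, the measure $\nu_W$ factorizes over the parts which meet at $o$. This proves (ii). It also shows that pendant trees may be added without changing $m$.

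The proof of Proposition \ref{russo} applies to any pair of vertices, including pairs with $W_{xy}=0$, so adding edges does not decrease $m$. As $W_{xy}\to\infty$, $m$ increases to $\int F(0)\rho\,d\beta_O$. By Lemma \ref{reduce} this is the correlation with $x$ and $y$ identified. Hence (i) holds.

For (iii) take $Y=A\cup\{a\}$ in Lemma \ref{reduce}. Identifications within $A$ do not change $\rho$. Thus $m(a,A)=\int\kappa(\sum_{y\in A}K_{ay})\rho$, while (i) applied to the weights $K$ gives $m(a,A_j)\ge\int\kappa(\sum_{y\in A_j}K_{ay})\rho$. The function $\kappa$ is increasing and concave with $\kappa(0)=0$, and therefore subadditive.
\end{proof}

The total mass of $\Et$ may be exponentially small in the size of the graph. We therefore need estimates relative to $\Et\,i_f^2$.

\begin{lemma}\label{moments}
Let $e=(x,y)$ and $f=(z,z')$ be any two edges, and let $W_e\ge1$.
\begin{itemize}
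\item[(i)] For $k\ge0$ we have $\Et[i_f^2|Z_e|^k]\le C_k\Et\,i_f^2$, where $C_k$ depends only on $k$.
\item[(ii)] Along a fibre of $e$ we have $|\partial_ri_f|\le|i_f|+c_f|\varphi_z-\varphi_y|+|i_e|K_e/W_e$.
\end{itemize}
\end{lemma}

\begin{proof}
Subtract a constant from $\varphi$ so that $\varphi_y=0$.

(i) The function $u=\psi\varphi$ solves $Hu=\one_a/\psi_a-\one_b/\psi_b$ on $X\setminus\{y\}$. In the restriction of $H$ to this set, the Schur complement at $x$ is $Ke^{-r}$. Hence the inverse has the form $A_0+e^rA_1$ with matrices which are constant on the fibre. Since $i_f=W_f(\psi_{z'}u_z-\psi_zu_{z'})$, the function $F^2i_f$ is a linear combination of $e^{-r},1,e^r,e^{2r}$. We can therefore write
\[
 i_f^2F=F^{-3}e^{-2r}p(\zeta)^2,\qquad\zeta=\sqrt K(e^r-1),
\]
where $p$ is a polynomial of degree at most three. Let $\norm p$ be the Euclidean norm of its coefficients.

Put $s=\sqrt Kr$. Then $q_K\,dr=(2\pi)^{-1/2}e^{-Z_e^2/2}ds$, $|r|\le|s|\le|Z_e|$ and $|\zeta|\le|s|e^{|s|}$. Moreover, $F(0)^3F^{-3}e^{-2r}$ lies between $e^{-4|s|}$ and $e^{4|s|}$. Thus
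\[
 \int|Z_e|^ki_f^2Fq_K\,dr\preceq F(0)^{-3}\norm p^2 .
\]
For $0\le s\le1$ we have $Z_e\le2$ and $1\le d\zeta/ds\le3$. Hence
\[
 F(0)^{-3}\norm p^2\preceq F(0)^{-3}\int_0^1p(\zeta)^2d\zeta\preceq\int i_f^2Fq_K\,dr .
\]
Integration over the fibres proves (i).

(ii) A common factor in the conductances does not change the current, so we may differentiate in the direction $\dot v=h$. With $u=\dot\varphi+h\varphi$ we find
\[
 \partial_ri_f=c_f(h_{z'}\varphi_z-h_z\varphi_{z'})+c_f(u_z-u_{z'}).
\]
The left side is divergence-free as a function of $f$. By \eqref{recip} this means that
\[
 Lu=\varphi Lh-hL\varphi=\delta(\one_x-\one_a)-h_b(\one_a-\one_b).
\]
Consequently
\[
 \partial_ri_f=(h_z-h_b)i_f-c_f\varphi_z(h_z-h_{z'})+\delta\,i'_f,
\]
where $i'$ is the unit current from $x$ to $a$ (zero if $x=a$). Since $|i'_f|\le1$, the claim follows.
\end{proof}

\section{The interpolating model}

We pass from $\Cy_N$ to $\Cy_{N/2}$ by moving neighboring rows and columns together in pairs. The motion does not change the resistance of the cylinder at $V=0$. Its effect on $m$ is therefore of second order in $1/W$, and can be balanced by a bounded change of $W$.

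\subsection{The definition of $\Cy_N^\alpha$}

Let $N$ be even, $W\ge2$ and $0\le\alpha<1$. Give the edge $e=\{x,x+\ee_j\}$ of $\Z^2$ the length
\[
 \ell_e=\ell_j(x)=1+s_e\alpha,\qquad s_e=(-1)^{x_j}.
\]
We call $e$ \emph{long} if $s_e=1$ and \emph{short} otherwise. The short edges form disjoint squares, called \emph{blocks}. The edges of $\Cy_N$ at $a$ and $b$ are regarded as halves of long edges.

\begin{definition}
The graph $\Cy_N^\alpha$ is $\Cy_N$ with the weight of each edge equal to $W$ divided by its length. Its correlation between $a$ and $b$ is denoted by $m_N(\alpha,W)$.
\end{definition}

All weights are at least $W/2$. As $\alpha\to1$ the blocks are contracted, and neighboring blocks are joined by two edges of weight $W/2$. Lemma \ref{mono}(i) and monotonicity give
\begin{equation}\label{ends}
 m_N(0,W)=m_N(W),\qquad\lim_{\alpha\to1,\,W'\to W}m_N(\alpha,W')=m_{N/2}(W).
\end{equation}

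Let $J_j(x)$ be the current from $x$ to $x+\ee_j$. We extend it to the torus $\T=(\Z/2N\Z)\times(\Z/4N\Z)$ by
\[
 J_1(-x_1,x_2)=J_1(x_1,x_2),\qquad J_2(1-x_1,x_2)=-J_2(x_1,x_2).
\]
This corresponds to odd reflection of $\varphi$ about its values at the two ends of the cylinder. The field $J$ is divergence-free on all of $\T$. We extend $V$ by even reflection. Each edge $e$ of $\T$ inherits the numbers $K_e$ and $\pi_e=\psi_x\psi_y$ from the corresponding edge $\{x,y\}$ of $\Cy_N^\alpha$. With sums over the edges of $\T$, define
\[
 S=\Et\sum_eJ_e^2,\qquad T(J)=\sum_es_eJ_e^2 .
\]
The torus covers each inner edge twice and replaces each half edge by a full one. Hence \eqref{russo2} and the chain rule yield
\begin{align}
 16W^2\partial_Wm_N&=(1+O(W^{-1}))\,(S+\alpha\Et\,T(J)),\label{dW}\\
 16W^2\partial_\alpha m_N&=-W\Et\,T(J)+\Et\sum_es_eJ_e^2\frac W{K_e}+O(W^{-1/2}S).\label{dalpha}
\end{align}

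\subsection{Regularity of the current}

Write $\partial_j$ and $\bar\partial_j$ for the forward and backward differences, and $\norm\cdot$ for the $\ell^2$ norm. Label each face by its lower left corner $x$, and put
\[
 P=\partial_1J_2,\qquad Q=-\partial_2J_1,\qquad\omega=\vartheta P+(1-\vartheta)Q,\qquad\vartheta=\frac{\ell_2}{\ell_1+\ell_2}.
\]
Thus $(\ell_1+\ell_2)\omega$ is the circulation of $\ell_eJ_e$ around the face. We have $\vartheta=\frac12$ if $x_1+x_2$ is even, and $\vartheta=(1\pm\alpha)/2$ otherwise. These formulas define $\omega$ also for $\alpha=1$.

\begin{lemma}\label{divcurl}
On any torus with even sides, every divergence-free $J$ satisfies
\[
 |T(J)|\le\norm{\nabla J}^2\preceq\norm\omega^2,
\]
with a constant independent of the torus and of $\alpha\in[0,1]$.
\end{lemma}

\begin{proof}
Let $R=\bar\partial_1J_1=-\bar\partial_2J_2$. Then
\[
 \bar\partial_2P=-\partial_1R,\qquad\bar\partial_1Q=-\partial_2R,\qquad\sum PQ=\norm R^2,
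\]
where the last identity follows by summation by parts. Furthermore,
\[
 \sum(-1)^{x_1}J_1^2=-\frac12\sum(-1)^{x_1}J_1\,\partial_1R=\frac12\sum(-1)^{x_1}PQ,
\]
and similarly for $J_2$. As $\norm{\nabla J}^2=\norm P^2+\norm Q^2+2\norm R^2$, the first inequality follows.

The identities for $\bar\partial_2P$ and $\bar\partial_1Q$ bound $P$ and $Q$ on the odd faces by their values on the even faces and by $R$. Since $P+Q=2\omega$ on the even faces, we get
\[
 \norm{\nabla J}^2\preceq\sum_{\rm even}(P^2+Q^2)+2\norm R^2=4\sum_{\rm even}\omega^2+2\sum_{\rm odd}PQ .
\]
If $PQ>0$, then $\min(|P|,|Q|)\le|\omega|$. So $PQ\le|\omega|(|P|+|Q|)$ in all cases, and $\norm{\nabla J}^2\preceq\norm\omega^2+\norm\omega\norm{\nabla J}$. This gives the second inequality.
\end{proof}

We also need the lemma in Fourier variables. A field which is multiplied by $e^{\mathrm ik_j}$ under translation by $2\ee_j$ is determined by its eight values on the edges of one period cell. If $k\ne0$ in $(\R/2\pi\Z)^2$, the divergence-free fields of this type form a four-dimensional space which depends continuously on $k$. Lemma \ref{divcurl} holds for them with sums over one cell. For $k\in2\pi\mathbb Q^2$ this follows by taking real and imaginary parts, and for other $k$ by continuity. In particular, the map from such a field to the vector $\widehat\omega\in\mathbb C^4$ of the values of $\omega$ in the cell is injective, and hence bijective. We conclude that
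\begin{equation}\label{symbol}
 \sum_{e\in\rm cell}s_e|J_e|^2=\widehat\omega^*M_\alpha(k)\widehat\omega,
\end{equation}
where the Hermitian matrix $M_\alpha(k)$ is bounded and continuous on $[0,1]\times\{k\ne0\}$.

Next we relate $\omega$ to $V$. For $p\in\R^2$ and an edge field $\phi=(\phi_1,\phi_2)$ define
\[
 \omega[p,\phi](x)=\vartheta p_2\big(\phi_1(x)+\phi_1(x+\ee_2)\big)-(1-\vartheta)p_1\big(\phi_2(x)+\phi_2(x+\ee_1)\big).
\]
Sums over $z$ run over the points of $\T$ with even coordinates, so that $J(z)=(J_1(z),J_2(z))$ consists of currents in long edges. The symbol $o(\cdot)$ refers to the limit $\min(N,W)\to\infty$.

We shall repeatedly use the following consequence of \eqref{etaZ} and Lemma \ref{moments}(i). If $\bar\eta$ is the maximum of $|\eta_e|$ over a bounded number of edges, then for fixed $k,A\ge0$ and any edges $f,f'$
\begin{equation}\label{local}
 \Et\big[|J_fJ_{f'}|\,\bar\eta^{\,k}e^{A\bar\eta}\big]\preceq W^{-k/2}\,\Et[J_f^2+J_{f'}^2].
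\end{equation}

\begin{lemma}\label{regular}
The following statements hold uniformly in $\alpha$.
\begin{itemize}
\item[(i)] $\Et\norm\omega^2+\Et\norm{\nabla J}^2\preceq S/W$.
\item[(ii)] Any fixed number of columns contributes $o(S)$ to $S$ and $o(S/W)$ to $\Et\norm\omega^2$.
\item[(iii)] For fixed $x\in\Z^2$ we have $\Et\sum_z\big|\omega(z+x)-\omega[J(z),\nabla V](z+x)\big|^2=o(S/W)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Ohm's law, $\ell_eJ_e/\pi_e$ has zero circulation around every face of $\T$, including those cut by the lines of reflection. If $e_0$ is one edge of the face, then
\begin{equation}\label{ohm}
 \omega=\sum_{e}\pm\frac{\ell_e}{\ell_1+\ell_2}J_e\Big(1-\frac{\pi_{e_0}}{\pi_e}\Big),
\end{equation}
where the sum is over its four edges, with the signs of the circulation. Let $\bar\eta$ be the largest $|\eta_e|$ on the corresponding face of $\Cy_N$. Then $|\log(\pi_e/\pi_{e_0})|\le2\bar\eta$. By \eqref{local}, $\Et\,\omega^2\preceq W^{-1}\Et\sum_eJ_e^2$ on each face. Together with Lemma \ref{divcurl} this gives (i).

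Compare a column with each of the $n\le N$ columns which follow it, and average. This bounds the sum of $|J|^2$ over the column by $2n^{-1}\norm J^2+2n\norm{\nabla J}^2$. The choice $n=\min(N,\lfloor\sqrt W\rfloor)$ gives (ii).

In (iii) we may discard faces near the lines of reflection, by (ii) and \eqref{local}. Replace $1-\pi_{e_0}/\pi_e$ in \eqref{ohm} by $\log(\pi_e/\pi_{e_0})$. By \eqref{local} the sum of the squared errors has expectation $O(S/W^2)$. Then replace each $J_e$ by the parallel component $J_j(z)$. By the Cauchy--Schwarz inequality, (i) and \eqref{local},
\[
 \Et\sum_z|J_e-J_j(z)|^2\bar\eta^2\preceq(S/W)^{1/2}(S/W^2)^{1/2}=o(S/W).
\]
The remaining expression is $\omega[J(z),\nabla V]$.
\end{proof}

\subsection{Convergence of the conditional covariances}

For $\alpha\in[0,1]$ consider the network $\Z^2$ with resistances $\ell_e$, where edges of zero resistance are contracted. It is recurrent, so the effective resistances in large boxes with free and with wired boundary have the same limit $\Res_\alpha$. For $e=(x,y)$ and $e'=(x',y')$ put
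\begin{equation}\label{polar}
 \Gamma_\alpha(e,e')=\tfrac12\big(\Res_\alpha(x,y')+\Res_\alpha(y,x')-\Res_\alpha(x,x')-\Res_\alpha(y,y')\big).
\end{equation}
This is the covariance of the gradient $\phi^\alpha$ of the Gaussian free field of the network. The function $\Gamma_\alpha(e,\cdot)$ is the voltage drop of the unit current between the ends of $e$. This current has finite energy, so $\Gamma_\alpha(e,e')\to0$ as $e'\to\infty$.

\begin{lemma}\label{cov}
Let $\min(N,W)\to\infty$ and $\alpha\to\alpha_*\in[0,1]$. For fixed edges $e,e'$ and $j,l\in\{1,2\}$,
\begin{align}
 \Et\sum_zJ_{e+z}^2\,\big|W/K_{e+z}-\Gamma_{\alpha_*}(e,e)\big|&=o(S),\label{cov1}\\
 \Et\sum_zJ_j(z)J_l(z)\big(W\eta_{e+z}\eta_{e'+z}-\Gamma_{\alpha_*}(e,e')\big)&=o(S).\label{cov2}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{regular}(ii) and \eqref{local} we may discard all $z$ within any fixed distance of the lines of reflection. By symmetry it suffices to treat the original half of $\T$. We suppress the shift by $z$ and write $e=(x,y)$, $e'=(x',y')$. With the function $h$ of the fibre of $e$, set
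\[
 \Gamma(e,e')=\frac W{K_e}(h_{x'}-h_{y'})=W\pi_e\operatorname{Cov}(U_x-U_y,\,U_{x'}-U_{y'}\mid V).
\]
Then $|\Gamma|\le2$ and $\Gamma(e,e)=W/K_e$. Moreover, $\Gamma$ is given by \eqref{polar} with $\Res_\alpha$ replaced by $W\pi_e\Res$. The latter is the effective resistance for the edge resistances $\ell_f\pi_e/\pi_f$.

Fix a large $n$. Suppose that $|\eta_f|\le W^{-1/4}$ for all edges which meet $z+B_n$. Then the resistances of these edges are $\ell_f(1+o(1))$. By Rayleigh monotonicity, $W\pi_e\Res$ lies between the wired and the free resistance of this box. These two are continuous functions of the edge resistances, also at zero. Thus $|\Gamma-\Gamma_{\alpha_*}|\le\ep_n+o(1)$, where $\ep_n\to0$ as $n\to\infty$. By \eqref{local}, the complementary event contributes $O(n^2W^{-1/2}S)$ to any sum weighted with $J_f^2$. We conclude that
\begin{equation}\label{gammaconv}
 \Et\sum_zJ_f^2\,|\Gamma(e,e')-\Gamma_{\alpha_*}(e,e')|=o(S)
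\end{equation}
for every edge $f$ in a fixed position relative to $z$. This includes \eqref{cov1}.

For \eqref{cov2} write $\Pi=J_j(z)J_l(z)$. We integrate by parts on the fibres of $e$, using $\partial_rq_K=-K\sinh r\,q_K$ and $\partial_r\eta_{e'}=h_{x'}-h_{y'}$. The result is
\begin{equation}\label{ibp}
 W\Et[\Pi\,\eta_{e'}\sinh\eta_e]=\Et[\Pi\,\Gamma(e,e')]+\Et\Big[\frac W{K_e}\eta_{e'}\Big(\partial_r\Pi+\Pi\frac{F'}F\Big)\Big].
\end{equation}
Let $\bar\eta$ and $\bar J$ be the maxima of $|\eta_f|$ and $|J_f|$ over a sufficiently large fixed box around $z$. We claim that $|\partial_r\Pi|\preceq\bar J^2e^{A\bar\eta}$ for a fixed $A$, uniformly in $\alpha$.

To see this, apply Lemma \ref{moments}(ii) to a long edge $f$ at $z$. Since $W_f\le W$ and all weights are at least $W/2$, Ohm's law along a path gives $c_f|\varphi_z-\varphi_y|\preceq\bar Je^{A\bar\eta}$. Next, $K_e\pi_e$ is at most the total conductance of any cut between $x$ and $y$. If $e$ is short, take the four edges at $x$. If $e$ is long, take the eight edges which leave the block of $x$. In both cases their weights are at most $W_e$, so $K_e/W_e\preceq e^{A\bar\eta}$. This proves the claim.

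By \eqref{local}, the sum over $z$ of the last term in \eqref{ibp} is now $O(W^{-1/2}S)$. Replacing $\sinh\eta_e$ by $\eta_e$ on the left costs $O(S/W)$. Hence \eqref{cov2} follows from \eqref{gammaconv}.
\end{proof}

\begin{proposition}\label{ratio}
There is a continuous function $\chi$ on $[0,1]$ such that
\[
 \sup_{0\le\alpha<1}\Big|\frac{\partial_\alpha m_N(\alpha,W)}{\partial_Wm_N(\alpha,W)}-\chi(\alpha)\Big|\to0\qquad\text{as }\min(N,W)\to\infty .
\]
\end{proposition}

\begin{proof}
Consider a sequence as in Lemma \ref{cov}. It suffices to show that the ratio has a limit $\chi(\alpha_*)$ which depends only on $\alpha_*$. Continuity then follows by a diagonal argument, and uniformity by compactness. After passing to a subsequence we may assume that
\[
 \frac1S\,\Et\sum_zJ(z)J(z)^T\to pp^T+p'p'^T
\]
for some $p,p'\in\R^2$. Lemma \ref{regular}(i) gives $|p|^2+|p'|^2=\frac14$.

Let $\Omega(z)\in\R^4$ collect the values of $\omega$ on $z+\{0,1\}^2$, and let $\widehat\Omega(k)$ be its unitary discrete Fourier transform in $z/2$. Define the positive semidefinite matrix measure
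\[
 \sigma_{N,W}=\frac WS\sum_k\Et\big[\widehat\Omega(k)\widehat\Omega(k)^*\big]\,\delta_k .
\]
Its mass is bounded by Lemma \ref{regular}(i). Its Fourier coefficients are
\[
 \frac WS\,\Et\sum_z\Omega(z+x)\Omega(z)^T,\qquad x\in2\Z^2 .
\]
By Lemma \ref{regular}(iii) and \eqref{cov2}, they converge to the Fourier coefficients of $\sigma^p+\sigma^{p'}$. Here $\sigma^p$ is the spectral measure of the $2\Z^2$-stationary Gaussian field $\omega[p,\phi^{\alpha_*}]$. Hence $\sigma_{N,W}$ converges weakly to $\sigma^p+\sigma^{p'}$.

The Fourier coefficients of the limit tend to zero at infinity, so it has no atom at $k=0$. By Lemma \ref{divcurl}, the mode $k=0$ therefore contributes $o(1)$ to $(W/S)\Et\,T(J)$. For the other modes we use \eqref{symbol}. Since $M_\alpha(k)$ is bounded, and continuous away from $k=0$, we get
\[
 \frac WS\,\Et\,T(J)\to\int\tr\big(M_{\alpha_*}\,d(\sigma^p+\sigma^{p'})\big).
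\]
Now insert this limit, \eqref{cov1} and Lemma \ref{regular}(i) into \eqref{dW} and \eqref{dalpha}. The ratio of the derivatives tends to $\Theta(p)+\Theta(p')$, where
\[
 \Theta(p)=-\int\tr(M_{\alpha_*}d\sigma^p)+\sum_{j=1}^2p_j^2\sum_{e\in{\rm cell},\ e\parallel\ee_j}s_e\Gamma_{\alpha_*}(e,e).
\]

The function $\Theta$ is a quadratic form determined by the periodic network. That network is invariant under $x_1\mapsto1-x_1$ and under exchange of the coordinates. These maps preserve $T$, the divergence condition and the law of $\phi^{\alpha_*}$. They transform $\omega$ and $\omega[p,\phi]$ in the same way, provided that $p$ is transformed as a vector. Hence $\Theta(p_1,p_2)=\Theta(-p_1,p_2)=\Theta(p_2,p_1)$, and $\Theta(p)=\Theta(\ee_1)|p|^2$. The limit is therefore $\Theta(\ee_1)/4$ for every subsequence.
\end{proof}

\section{Asymptotics of the localization length}

Proposition \ref{ratio} shows that a refinement is equivalent to a shift of $W$ by $\int_0^1\chi$. Since this holds for all large $N$ and $W$, we can identify the integral in the regime where $N$ is fixed and $W\to\infty$.

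\subsection{The size of the step}

\begin{lemma}\label{oneloop}
For fixed $N$ we have $g_N(W)=W-d_N+o(1)$ as $W\to\infty$. The numbers $d_N-\frac1{2\pi}\log N$ are bounded.
\end{lemma}

\begin{proof}
Write the weights of $\Cy_N$ as $Ww_e$. By Lemma \ref{reduce}, $K_{ab}$ has the distribution of $W\Phi(e^V)$, where $V$ belongs to the graph with $a$ and $b$ identified and is rooted there, and
\[
 \Phi(\psi)=\min_{f_a=0,\,f_b=1}\sum_ew_e\psi_x\psi_y(f_x-f_y)^2 .
\]
For $\psi=\one$ the minimizer is $f_x=(x_1-\frac12)/N$, and $\Phi(\one)=4$. Let $L_0$ be the Laplacian with weights $w_e$ and zero values at $a$ and $b$. Let $G=L_0^{-1}$, extended by zero. For $u$ vanishing at $a$ and $b$ we have $\Phi(\one+u)=4+\Phi_1(u)+\Phi_2(u)+O(|u|^3)$ with
\begin{align*}
 \Phi_1(u)&=\sum_ew_e(u_x+u_y)(f_x-f_y)^2,\\
 \Phi_2(u)&=\sum_ew_eu_xu_y(f_x-f_y)^2-\langle Au,GAu\rangle .
\end{align*}
Here $A_{xy}=w_{xy}(f_x-f_y)$, that is, $A=L_0f-fL_0$.

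The density of $\sqrt WV$ converges pointwise to that of a Gaussian vector $u$ with covariance $G$. By \eqref{etaZ} all moments converge, and $\E|V|^3e^{C|V|}=O(W^{-3/2})$ for each $C$. Also $\E(e^V-\one)=0$ exactly, and $1/\Phi(e^V)\le e^{2\max|V|}$. Taylor's formula therefore gives
\[
 \E\frac1{\Phi(e^V)}=\frac14+\frac1W\Big(\frac{\E\Phi_1(u)^2}{64}-\frac{\E\Phi_2(u)}{16}\Big)+o(W^{-1}).
\]
By \eqref{kappa}, $\kappa(K)=1-\frac1{8K}+\frac9{128K^2}+O(K^{-3})$. This proves the expansion of $g_N$ with
\[
 d_N=-\tfrac14\E\Phi_2(u)+\tfrac1{16}\E\Phi_1(u)^2-\tfrac9{64}.
\]

The linear form $\Phi_1$ has $4N^2$ coefficients of size $O(N^{-2})$, and $\norm G\preceq N^2$. So $\E\Phi_1(u)^2$ is bounded in $N$. From $GAG=fG-Gf$ we get
\[
 \E\langle Au,GAu\rangle=\tr(A^TGAG)=2\sum_ew_e(f_x-f_y)^2G_{xy}.
\]
Since $|G_{xy}-G_{xx}|\le1$ for neighbors, it follows that
\[
 \E\Phi_2(u)=-\sum_ew_e(f_x-f_y)^2G_{xy}=-N^{-2}\tr G+O(1).
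\]
The eigenvalues of $L_0$ are $4\sin^2\frac{\pi j}{2N}+4\sin^2\frac{\pi l}{4N}$ with $1\le j\le N$ and $-2N<l\le2N$. Comparison with an integral gives $N^{-2}\tr G=\frac2\pi\log N+O(1)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
Put $\gamma'=\int_0^1\chi$ and $W^\pm(\alpha)=W-\int_0^\alpha\chi\pm\ep\alpha$. By Proposition \ref{ratio},
\[
 \frac d{d\alpha}m_{2N}(\alpha,W^\pm(\alpha))=(\pm\ep+o(1))\,\partial_Wm_{2N}
\]
uniformly in $\alpha<1$, and $\partial_Wm_{2N}>0$. In view of \eqref{ends}, the theorem holds with $\gamma'$ in place of $\gamma$.

Fix $N\ge M$ and let $W\to\infty$ in these inequalities. Lemma \ref{oneloop} gives $|d_{2N}-d_N-\gamma'|\le\ep$. Hence $d_{2^j}/j\to\gamma'$. By the same lemma $d_{2^j}/j\to\gamma$, so $\gamma'=\gamma$.
\end{proof}

\subsection{Estimates for fixed $W$}

\begin{lemma}\label{boxes}
For $n,k\ge1$ and $N\ge2$ we have
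\[
 \theta_n\ge\kappa(W)^n,\qquad\theta_{n+k}\le8n\,\theta_n\theta_k,\qquad\tfrac14\theta_{N+1}\le m_N\le4N\theta_{N-1}.
\]
Consequently $\xi(W)\in(0,\infty]$ is well defined and nondecreasing, and $-\frac1N\log m_N\to1/\xi$. If $8n\theta_n<1$ for some $n$, then $\xi<\infty$.
\end{lemma}

\begin{proof}
All the inequalities follow from Lemma \ref{mono}. For the first, keep a single path. For the second, identify $\partial B_n$ to get
\[
 \theta_{n+k}\le\theta_n\sum_{y\in\partial B_n}m(y,\partial B_{n+k}).
\]
In each term, identify the vertices outside $y+B_{k-1}$. The resulting inequality is of the type introduced by Hammersley and Simon; see \cite{Si}.

For the third, $\theta_{N+1}$ is at most four times the correlation of $0$ with the right side of $B_{N+1}$. Identifying the set $\{x_1\le0\}$ turns this graph into a subgraph of $\Cy_N$ with weights which are no larger. For the last, contract the edges at $a$ and $b$, and apply Lemma \ref{mono}(iii) to the first column.

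Iterating the second inequality gives $\limsup_k\frac1k\log\theta_k\le\frac1n\log(8n\theta_n)$ for each $n$. The remaining claims follow.
\end{proof}

To start the iteration of Theorem \ref{step} we need a finite value of $\xi$. The next lemma supplies this qualitative input.

\begin{lemma}\label{finite}
For every $W\ge1$ we have $\xi(W)<\infty$.
\end{lemma}

\begin{proof}
A unit current from $0$ to $\partial B_n$ crosses the $4(2k+1)$ edges leaving $B_k$ for each $k<n$. Hence $\sum i_e^2\ge\frac18\log n$, and \eqref{russo1} gives $W^2\partial_W\log\theta_n\ge\frac1{160}\log n$. Integrating from $2W$ to infinity, we recover the power law of \cite{Sa,KP}:
\begin{equation}\label{power}
 \theta_n(2W)\le n^{-t},\qquad t=1/(320W).
\end{equation}

In the rest of the proof constants may depend on $W$. Consider a cylinder with columns $0,\dots,3n$ and circumference $\lambda n$, where $\lambda\ge3$. Identify its end columns to vertices $a$ and $b$, and give all edges the weight $W$. We claim that
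\begin{equation}\label{slab}
 m(a,b)\le\tfrac12\quad\text{if }\lambda^{5/4}n^{-t}\text{ is sufficiently small.}
\end{equation}

Suppose that $m(a,b)>\frac12$. The same then holds for every weight $W'\in[W,2W]$, and we work with such a weight. Fix $\ep>0$ with $\sqrt\ep+\kappa(\ep)\le\frac14$. The event $\mathcal A=\{\psi_b\ge\ep,\ K_{ab}\ge\ep\}$ satisfies $\Et\one_{\mathcal A}\ge\frac14$, and hence $\Pro_a(\mathcal A)\ge\frac1{16}$. On this event
\[
 \sum_ei_e^2/c_e=\Res(a,b)=1/(K_{ab}\psi_b)\le\ep^{-2}.
\]

The $\lambda n^2$ horizontal edges between the columns $n$ and $2n$ satisfy $\sum|i_e|\ge n$. Call such an edge \emph{strong} if $c_e>\ep^2/(4\lambda)$. On $\mathcal A$, the Cauchy--Schwarz inequality shows that the others contribute at most $n/2$ to this sum. Thus $\sum i_e^2\ge n^2/(4\mathcal N)$, where $\mathcal N$ is the number of strong edges.

For $x$ in these columns, Lemma \ref{mono}(i) and \eqref{power} give $\E_a\sqrt{\psi_x}=m(x,a)\le n^{-t}$. By Markov's inequality, $\E_a\mathcal N\preceq\lambda^{5/4}n^{2-t}$. With probability at least $\frac1{32}$, the event $\mathcal A$ occurs and $\mathcal N\le32\E_a\mathcal N$. Now \eqref{russo1} gives
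\[
 \lambda^{-5/4}n^t\preceq\Et\sum_ei_e^2\preceq\partial_{W'}m(a,b).
\]
Integration over $[W,2W]$ yields $\lambda^{-5/4}n^t\preceq1$. This proves \eqref{slab}.

Let $N=n\lceil n^{t/2}\rceil$ with $n$ large. In $\Cy_N$, identify each of the columns $1,1+3n,1+6n,\dots$ to a vertex. Lemma \ref{mono} and \eqref{slab} with $\lambda=4N/n$ give $m_N\le2^{-\lfloor(N-1)/(3n)\rfloor}$. This decays faster than any power of $N$, so Lemma \ref{boxes} shows that $\xi<\infty$.
\end{proof}

\subsection{Iteration of the refinement}

\begin{proof}[Proof of Theorem \ref{length}]
Let $0<\ep<\gamma$, and take $M\ge2$ from Theorem \ref{step}. Take logarithms in that theorem, divide by $N$ and let $N\to\infty$. By Lemma \ref{boxes},
\[
 2\xi(W-\gamma-\ep)\le\xi(W)\le2\xi(W-\gamma+\ep)\qquad\text{for }W\ge M .
\]
Iterate each inequality until the argument falls in $[M-1,M]$. On this interval $\xi$ is bounded away from zero and infinity, by Lemmas \ref{boxes} and \ref{finite}. Therefore
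\[
 \frac{\log2}{\gamma+\ep}\le\liminf_{W\to\infty}\frac{\log\xi(W)}W\le\limsup_{W\to\infty}\frac{\log\xi(W)}W\le\frac{\log2}{\gamma-\ep}.
\]
Letting $\ep\to0$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
Let $s<1$. Fix a small $\ep$, and choose $M$ in Theorem \ref{step} to be a power of two. The values $N<M$ are covered by Lemma \ref{oneloop}. For $N=2^jM$ and large $W$, iteration gives
\[
 g_M(W-j(\gamma+\ep))\le g_N(W)\le g_M(W-j(\gamma-\ep)).
\]
Since $j\gamma/W\to s$ and $\ep$ is arbitrary, Lemma \ref{oneloop} gives $g_N(W)/W\to1-s$. For $s\ge1$, use $g_N(W)\le g_N((s+\ep)W)$ and the case just proved.

If $s>1$ and $\ep$ is small, the upper bound of Theorem \ref{step} can be iterated until the weight is below $M$, while the remaining size $N'$ still tends to infinity. Then $m_N(W)\le m_{N'}(M)\to0$.
\end{proof}

\section{Example: reinforced walks}

\subsection{The model problem}

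The vertex-reinforced jump process on $\Z^2$ jumps to a neighbor $y$ at rate $W(1+t_y)$, where $t_y$ is the time it has spent at $y$. The edge-reinforced random walk chooses an adjacent edge with probability proportional to $W$ plus the number of its earlier crossings. Start either walk at $0$, and let $p_n(W)$ be the probability that it reaches $\partial B_n$ before returning to $0$.

We use the following representation \cite[Thms.~1 and 2]{ST}. On a finite graph, the jump chain of the first process is a mixture of reversible Markov chains with conductances $c_e$, where $V$ has distribution $\Pro_0$. The second walk is the same mixture with independent ${\rm Gamma}(W,1)$ weights $W_e$.

\subsection{Results}

\begin{corollary}
For both walks, the upper and the lower limit of $-\frac1n\log p_n(W)$ as $n\to\infty$ are of the form $e^{-(2\pi+o(1))W}$ as $W\to\infty$.
\end{corollary}

\begin{proof}
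Let $W>2$, and identify $\partial B_n$ to a vertex $b$. Below, $\E$ includes the average over the weights, and constants may depend on $W$ but not on $n$. In both cases $\E W_e=W$ and $\E W_e^{-2}\le(W-2)^{-2}$. Put $\bar\theta_n=\E\,m(0,b)$. Proposition \ref{russo} and Jensen's inequality, applied to one edge at a time, give
\[
 \theta_n(W-2)\le\bar\theta_n\le\theta_n(W).
\]

Let $K=K_{0b}$ and $c=\sum_{e\ni0}c_e$. Given the conductances, the escape probability is $p=K\psi_b/c\le1$, and $p_n=\E p$. Since $e^{|\eta_e|}\le2+Z_e^2/W_e$, the moments $\E c^2$ and $\E c^{-1}$ are bounded in $n$. Integration over the fibres of $\{0,b\}$ gives
\[
 \E K=\E K\psi_b=\E pc,\qquad\E\sqrt{pc}=\E\sqrt K\kappa(K)\le(\bar\theta_n\,\E c)^{1/2}.
\]
Hence
\[
 p_n\le\E p^{1/4}\le(\E\sqrt{pc})^{1/2}(\E c^{-1/2})^{1/2}\preceq\bar\theta_n^{1/4}.
\]
Conversely, \eqref{kappa} gives $\kappa(K)\preceq K^{1/3}$, so that $\bar\theta_n^3\preceq\E pc\preceq p_n^{1/2}$. Both limits thus lie between $1/(4\xi(W))$ and $6/\xi(W-2)$, and Theorem \ref{length} applies.
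\end{proof}

\subsection{Discussion}

The error in Theorem \ref{step} is uniform because it is always compared with $\partial_Wm_N$. No estimate in Section 4 asks for $V$ to be nearly constant over long distances, or for $m_N$ to be bounded below. The limit in Proposition \ref{ratio} was taken by compactness, so we obtain no rate of convergence. In particular, we have not determined the power of $W$ which is expected to multiply $e^{2\pi W}$ in $\xi(W)$. That would require the next term in the ratio of the two derivatives.

\end{document}
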